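\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bz}{{\bar z}}
\newcommand{\bW}{\overline{W}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
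\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Singularities of the space of harmonic two-spheres]{Quadratic singularities of the space of\\ harmonic two-spheres in a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the singularities of the space of harmonic maps from the two-sphere to a round sphere of arbitrary dimension. Near any such map, the finite-dimensional reduction of the energy is an explicit cubic polynomial in suitable analytic coordinates. Hence the singularities are quadratic, and a Jacobi field is integrable as soon as it is integrable to second order. We also obtain the optimal exponent in the \L ojasiewicz--Simon inequality.
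\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In several moduli problems of geometric origin, the local equations of the moduli space can be chosen to be homogeneous quadrics. Arms, Marsden and Moncrief~\cite{AMM} proved this for zero sets of moment maps, Goldman and Millson~\cite{GM} for suitable representations of K\"ahler groups, and Verbitsky~\cite{Ve} for stable hyper-holomorphic bundles. For the critical set of a functional one can ask for more, namely that the finite-dimensional reduction of the functional be a cubic form.

We study this question for the energy $E(\phi)=\frac12\int|d\phi|^2$ of maps $\phi\colon\Sph^2\to\Sph^m$. Its nonconstant critical points are the harmonic two-spheres, or branched minimal two-spheres, in $\Sph^m$. Their theory begins with Calabi~\cite{Ca}. He showed that each of them is \emph{full} in a great sphere $\Sph^{2n}\subseteq\Sph^m$ of even dimension, meaning that its image spans $\R^{2n+1}$, and that it comes from a holomorphic curve in a twistor space. Barbosa~\cite{Ba} proved that the energy is $4\pi d$ for an integer $d$, and Fern\'andez~\cite{Fe} that the space of full maps has complex dimension $2d+n^2$.

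Much less is known about the local structure of these spaces. A Jacobi field is called \emph{integrable} if it is tangent to a curve of harmonic maps. Gulliver and White~\cite{GW} proved that all Jacobi fields are integrable when $m=2$. Full maps to $\Sph^4$ with $d\le6$ form a manifold, by the work of Bolton--Woodward~\cite{BW} and Bolton--Fern\'andez~\cite{BF}. On the other hand, Lemaire and Wood~\cite{LW} found non-integrable Jacobi fields along certain non-full maps to $\Sph^3$ and $\Sph^4$.

These come from \emph{extra eigenfunctions}, that is, solutions of $\Delta u+|d\phi|^2u=0$ which are not linear functions of $\phi$. Such solutions were studied by Montiel--Ros~\cite{MR} and Ejiri--Kotani~\cite{EK}. They occur in pairs, so that
\[ \dim\ker(\Delta+|d\phi|^2)=2n+1+2\nu \]
for an integer $\nu=\nu(\phi)\geq0$. Ejiri~\cite{Ej} and Kotani~\cite{Ko} showed that they characterise the limits of full maps into larger spheres.

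This leaves the problem of deciding which Jacobi fields are integrable, and of identifying the singularities. We solve it for all $m$ and $d$.

\begin{thm*}[Theorem~\ref{thm:main}]
Let $\phi\colon\Sph^2\to\Sph^m$ be a nonconstant harmonic map, full in $\Sph^{2n}$. Put $k=m-2n$ and $\nu=\nu(\phi)$. The finite-dimensional reduction of the energy at $\phi$ has real analytic coordinates
\[ (t,S,P)\in\R^a\times\Sym_\nu(\C)\times\Mat_{k\times\nu}(\C) \]
in which
\[ E=E(\phi)+\re\tr(SP^TP). \]
In particular, near $\phi$ the space of harmonic maps is the product of $\R^a$ with the quadratic cone $\{PS=0,\ P^TP=0\}$.
\end{thm*}

Every triple $(n,k,\nu)$ with $n\ge1$ occurs (Example~\ref{ex:all}). The results of \cite{Ej,Ko} describe which strata are adjacent to $\phi$, and those of \cite{LW} detect obstructions for $m\le4$. The theorem gives the analytic germ, together with its equations. In particular there are no obstructions beyond the first one.

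\begin{thm*}[Corollary~\ref{cor:integrable}]
A Jacobi field along a harmonic two-sphere in $\Sph^m$ is integrable if and only if it is integrable to second order.
\end{thm*}

Integrability governs the asymptotic behaviour of harmonic maps and of their heat flow~\cite{Si,AS,GW}. When it fails, Simon's theory provides a gradient inequality and rates of convergence with an unspecified exponent. For round targets we can compute this exponent. Let $\tau$ denote the tension field.

\begin{thm*}[Theorem~\ref{thm:LS}]
For all maps $\psi$ that are $C^{2,\alpha}$-close to $\phi$ we have
\[ |E(\psi)-E(\phi)|\le C\,\|\tau(\psi)\|_{L^2}^{3/2}. \]
The exponent $3/2$ is optimal if $k\nu>0$, and can be replaced by $2$ otherwise.
\end{thm*}

It follows that a smoothly convergent heat flow converges at the rate $O(1/t)$. Similarly, a harmonic map from the punctured three-ball converges to a smooth tangent map at the rate $O(1/|\log r|)$, see Corollary~\ref{cor:rates}.

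We close with a word on the proof. Calabi's argument with holomorphic differentials shows that products of eigenfunctions on $\Sph^2$ are linearly independent. This forces the cubic term of the energy to be the one above. We then construct enough harmonic maps to integrate the whole critical cone of that cubic. Finally, we show that an $\OO(k)$-invariant function with these two properties is equivalent to its cubic term. The last step needs $k$ to be large, and small values of $k$ are reached by passing to fixed points.

\subsection*{Structure of the paper}
Section~\ref{sec:model} is purely algebraic and contains the determinacy theorem for the cubic. In Section~\ref{sec:background} we recall the twistor description of harmonic two-spheres and study their eigenfunctions. Section~\ref{sec:full} deals with deformations inside $\Sph^{2n}$ and produces the coordinate $S$. In Section~\ref{sec:normal} we add the coordinate $P$ and prove the normal form. Consequences and examples are collected in Section~\ref{sec:applications}.

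%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The cubic model}\label{sec:model}

Fix integers $a,\nu,k\ge0$ and consider the real vector space $\R^a\times\Sym_\nu(\C)\times\Mat_{k\times\nu}(\C)$. Here $\Sym_\nu(\C)$ is the space of complex symmetric matrices. The real orthogonal group $\OO(k)$ acts on the last factor by left multiplication. The invariant function
\[ f(t,S,P)=\re\tr(SP^TP) \]
has critical set
\[ Z=\{(t,S,P)\mid PS=0,\ P^TP=0\}. \]
Throughout the paper we write $A=P^TP$ and $B=\bar P^TP$.

\begin{lemma}\label{lem:loj}
There is a constant $C$ such that $|f|\le C|\nabla f|^{3/2}$.
\end{lemma}
\begin{proof}
The norm of $\nabla f$ is comparable with $|PS|+|P^TP|$. Since
\[ (SP^TP)^2=(PS)^T(PS)(P^TP), \]
every eigenvalue of $SP^TP$ is bounded by $C|\nabla f|^{3/2}$.
\end{proof}

The next lemma is in the spirit of the reducedness of the varieties of complexes~\cite{DS}.

\begin{lemma}\label{lem:ideal}
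Assume $k\ge2\nu$. In the ring of $\OO(k)$-invariant real analytic germs at $0$, the ideal of germs vanishing on $Z$ is generated by the real and imaginary parts of the entries of $A$ and $BS$.
\end{lemma}
\begin{proof}
The pair $(A,B)$ is linearly equivalent to the Gram matrix of the $2\nu$ columns of $\re P$ and $\operatorname{Im}P$. By the first fundamental theorem for $\OO(k)$, an invariant germ is a formal power series in $t,S,\bar S$ and this Gram matrix. The series converges, because every complex symmetric matrix $G$ of size $2\nu\le k$ can be written as $Q^TQ$ with $\|Q\|^2=\|G\|$. So our ring is a ring of convergent power series.

Ideals in such a ring are closed in the adic topology, and $Z$ is a cone. It is therefore enough to treat polynomials, and we may allow complex coefficients. Since $k\ge2\nu$, the image of $Z$ consists of all $(t,S,A,B)$ with $A=0$, $B\ge0$ and $BS=0$. We reduce modulo $A,\bar A$ and take the coefficients of the monomials in $t$. It remains to prove the following claim, where $T$ is a second symmetric matrix of variables: the ideal $I_0\subset\C[B,S,T]$ of the set
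\[ \Sigma=\{B=\bar B^T\ge0,\ T=\bar S,\ BS=0\} \]
equals the ideal $I$ generated by the entries of $BS$ and $B^TT$.

Clearly $I\subseteq I_0$. Let $(g,h)\in\GL_\nu\times\GL_\nu$ act on polynomials by the substitution
\[ (B,S,T)\mapsto(h^TBg,\ g^{-1}Sg^{-T},\ h^{-1}Th^{-T}). \]
This preserves $I$. It also preserves $I_0$, since the Zariski dense subgroup $\{h=\bar g\}$ preserves $\Sigma$.

Let $F_\mu$ be the irreducible $\GL_\nu$-module attached to a partition $\mu$. We use the classical decompositions \cite[\S\S5.6--5.7]{GoW}
\[ \C[B]=\bigoplus_\mu F_\mu\boxtimes F_\mu,\qquad \C[S]=\bigoplus_{\lambda}F_\lambda^*,\qquad \C[T]=\bigoplus_{\kappa}F_\kappa^*, \]
in which $\lambda$ and $\kappa$ have even parts. The highest weight vectors are the monomials in the upper left principal minors of $B$, and in the lower right principal minors of $S$ and $T$.

Let $E_{jl}^B$ and $E_{jl}^S$ be the derivations by which the elementary matrices of the first $\mathfrak{gl}_\nu$ act on the variables $B$ and $S$. The operator $\Omega=\sum_{j,l}E^B_{jl}E^S_{lj}$ has coefficients that are linear combinations of the entries $\sum_jB_{ij}S_{jp}$ of $BS$. Hence its image lies in $I$.

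On the other hand, $2\Omega$ is the Casimir operator of $F_\mu\otimes F_\lambda^*$ minus those of the two factors. So $\Omega$ acts by $-\sum_i\mu_i\lambda_{\nu+1-i}\le0$ on the Cartan product, and by a strictly smaller scalar on every other constituent. The same holds for the second copy of $\GL_\nu$. Therefore every irreducible constituent of
\[ (F_\mu\otimes F_\lambda^*)\boxtimes(F_\mu\otimes F_\kappa^*) \]
lies in $I$, except possibly the Cartan product when the lengths satisfy $\ell(\mu)+\ell(\lambda)\le\nu$ and $\ell(\mu)+\ell(\kappa)\le\nu$.

These exceptional modules are pairwise non-isomorphic. If $I_0\ne I$, then $I_0$ contains one of them, and hence its highest weight vector, which is a monomial in the minors above. Put $r=\ell(\mu)$. That monomial equals $1$ at the point
\[ B=\operatorname{diag}(1_r,0),\qquad S=T=\operatorname{diag}(0,1_{\nu-r}) \]
of $\Sigma$, a contradiction.
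\end{proof}

\begin{thm}[Determinacy of the cubic]\label{thm:det}
Assume $k\ge2\nu$. Let $F=f+R$ be an $\OO(k)$-invariant real analytic germ such that $R$ vanishes to order at least $4$ at the origin and $dF=0$ on $Z$. Then $F\circ\chi=f$ for an $\OO(k)$-equivariant analytic diffeomorphism germ $\chi$ tangent to the identity.
\end{thm}
\begin{proof}
We use Moser's path method. Let $X_i$ run over the invariant vector fields
\[ \dot S=C\quad(C\in\Sym_\nu(\C)),\qquad\qquad \dot P=\bar PC\quad(C\in\Mat_{\nu\times\nu}(\C)), \]
with $C$ in a real basis. Then $X_if$ equals $\re\tr(CA)$ in the first case and $2\re\tr((BS)^TC)$ in the second. These polynomials are homogeneous of degree $d_i=2$ and $d_i=3$ respectively, and they generate the ideal of Lemma~\ref{lem:ideal}.

We have $dR=0$ on $Z$, and so $R=0$ on $Z$ because $Z$ is a cone. Hence
\[ R=\sum_jc_j\,X_jf,\qquad X_iR=\sum_jM_{ij}\,X_jf \]
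with invariant coefficients. The generators being homogeneous, we may discard the low order terms of the coefficients and assume
\[ \ord c_j\ge4-d_j,\qquad \ord M_{ij}\ge1+d_i-d_j. \]
In particular $M(0)$ is strictly block triangular. Thus $1+sM$ is invertible near the origin for all $s\in[0,1]$, and the $(j,i)$ entry of its inverse has order at least $d_j-d_i$. The invariant vector field
\[ Y_s=-\sum_{i,j}c_j\,\big((1+sM)^{-1}\big)_{ji}\,X_i \]
therefore vanishes to second order at the origin, and it satisfies $Y_s(f+sR)=-R$. Its flow $\chi_s$ is defined near the origin for $s\in[0,1]$, and $(f+sR)\circ\chi_s$ does not depend on $s$. Take $\chi=\chi_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Harmonic two-spheres and their eigenfunctions}\label{sec:background}

\subsection{Horizontal bundles}
Scalar products $\la\,,\ra$ are extended complex bilinearly, and $\perp$ refers to this extension. We identify skew endomorphisms with bivectors by $(a\wedge b)c=\la a,c\ra b-\la b,c\ra a$. Subscripts $z,\bz$ denote derivatives in a local holomorphic coordinate on $\Sph^2$. An expression with one derivative of each kind is integrated against the Euclidean area element of that coordinate. We shall often use that on $\Sph^2$ every closed $1$-form is exact and every $(0,1)$-form is $\bar\partial$-exact.

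A map $\phi$ to a unit sphere is harmonic if and only if
\begin{equation}\label{eq:harm}
\phi_{z\bz}+\varrho\,\phi=0,\qquad \varrho=\la\phi_z,\phi_\bz\ra .
\end{equation}
A real vector field $v\perp\phi$ is a Jacobi field if and only if $v_{z\bz}+\varrho v$ is a multiple of $\phi$. Put $V=\C^{2n+1}$, and use the same letter for the trivial bundle with this fibre.

\begin{defn}
A \emph{horizontal bundle} is an isotropic subbundle $W\subset V$ of rank $n$ such that $w_\bz\in W$ and $w_z\in W^\perp$ for every smooth local section $w$ of $W$.
\end{defn}

For such a bundle $V=W\oplus\C\phi\oplus\bW$, where $\phi=\phi_W$ is a real unit vector field orthogonal to $W$, unique up to sign. We have $W^\perp=W\oplus\C\phi$. Differentiating $\la\phi,w\ra=0$ gives $\phi_\bz\in W$. Hence $\phi_{z\bz}$ is a real section of $W^\perp$, and $\phi_W$ is harmonic. The converse is classical.

\begin{thm}[{\cite{Ca,Ba}}]\label{thm:calabi}
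A nonconstant harmonic map $\phi\colon\Sph^2\to\Sph^m$ is full in some $\Sph^{2n}$, and $\phi=\phi_W$ for a horizontal bundle $W\subset\C^{2n+1}$. Moreover $E(\phi)=4\pi d$ and $\deg W=-2d$ for an integer $d$.
\end{thm}

Let $\pi_W$ and $\pi_{\bW}$ be the projections of the above decomposition. The skew endomorphism $J=\pi_W-\pi_{\bW}$ satisfies
\begin{equation}\label{eq:J}
J\phi=0,\qquad J_z=\phi\wedge\phi_z,\qquad J_\bz=-\phi\wedge\phi_\bz .
\end{equation}
The second identity follows by differentiating $J\phi=0$, $Jw=w$ and $J\bar w=-\bar w$. The third is its conjugate.

\subsection{Products of eigenfunctions}
For the rest of this section $\phi=\phi_W$ is full in $\Sph^{2n}$. Let $N$ be the space of complex solutions of $u_{z\bz}+\varrho u=0$ on $\Sph^2$. It is the radical of the symmetric form
\[ \cQ(u,u')=\int\big(\la du,du'\ra-|d\phi|^2uu'\big)=-4\int u'\,(u_{z\bz}+\varrho u). \]
We regard $V$ as a subspace of $N$ via $c\mapsto\la c,\phi\ra$. The next proof adapts the isotropy argument of~\cite{Ca}.

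\begin{lemma}\label{lem:products}
The multiplication map $\Sym^2N\to C^\infty(\Sph^2,\C)$ is injective. In particular, if $y\colon\Sph^2\to V$ has components in $N$ and $\la y,\phi\ra=0$, then $y=C\phi$ for a constant skew matrix $C$.
\end{lemma}
\begin{proof}
Let $\bu$ be a vector whose components form a basis of $N$, and let $b$ be a symmetric form with $b(\bu,\bu)=0$. We show by induction on $l=i+j$ that $b(\partial_z^i\bu,\partial_z^j\bu)=0$.

Differentiating the identities of order $l-1$ gives $b(\partial_z^i\bu,\partial_z^j\bu)=(-1)^ib(\bu,\partial_z^l\bu)$. If $l$ is odd, this vanishes by symmetry. If $l=2j$, the inductive hypothesis shows that $b(\partial_z^j\bu,\partial_z^j\bu)\,dz^{2j}$ does not depend on the coordinate. This differential is holomorphic, since $\partial_\bz\partial_z^j\bu=-\partial_z^{j-1}(\varrho\bu)$. So it vanishes, the domain being $\Sph^2$.

The same argument applies to $\partial_\bz$. By the equation, every mixed derivative of $\bu$ is a combination of pure ones. Hence, for every $p\in\Sph^2$, the real analytic function $b(\bu(p),\bu(\cdot))$ vanishes to infinite order at $p$. It is then identically zero, and $b=0$.

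The last assertion follows by reading $\sum_iy_i\phi_i=0$ in $\Sym^2N$.
\end{proof}

\subsection{Holomorphic description of the extra eigenfunctions}
Let $\Gamma=\Gamma_W=H^0(\Sph^2,V/W)$. Any smooth map $\xi\colon\Sph^2\to V$ with $\xi_\bz\in W$ represents an element of $\Gamma$, and the function $u_\xi=\la\xi,\phi\ra$ depends only on that element. Let $H=H_W\subseteq\Gamma$ be defined by the condition $\xi_z\in W^\perp$, which is also independent of the representative. It contains the constants.

Unless stated otherwise we use the representative $\xi=u\phi+\sigma$, with $u=u_\xi$ and $\sigma$ a section of $\bW$. Since $\sigma_z\in\bW$ and $\sigma_\bz\in\bW\oplus\C\phi$, we get
\begin{equation}\label{eq:xi}
\xi_\bz=u\phi_\bz,\qquad \xi_z=u_z\phi+D\xi,\qquad\text{where } D\xi=u\phi_z+\sigma_z\in\bW .
\end{equation}
Thus $H=\ker D$. Differentiating $u_\bz=\la\xi,\phi_\bz\ra$ gives
\begin{equation}\label{eq:Lu}
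u_{z\bz}+\varrho u=\la\xi_z,\phi_\bz\ra .
\end{equation}

\begin{lemma}\label{lem:Q}
The radical of the form $(\xi,\xi')\mapsto\cQ(u_\xi,u_{\xi'})$ on $\Gamma$ is $H$. Moreover
\[ \cQ(u_\xi,\overline{u_{\xi'}})=-4\int\la D\xi,\overline{D\xi'}\ra . \]
\end{lemma}
\begin{proof}
For every smooth section $w$ of $W$ we have
\begin{equation}\label{eq:parts}
\int\la\xi_z,w_\bz\ra=-\int\la\xi_{z\bz},w\ra=0,
\end{equation}
because $\xi_{z\bz}\in W^\perp$. By \eqref{eq:xi} and \eqref{eq:Lu}, $\cQ(u_\xi,u_{\xi'})=-4\int\la\xi_z,\xi'_\bz\ra$. By \eqref{eq:parts} we may use any representative of $\xi'$ in this integral. Then $\bar\partial\xi'$ is an arbitrary $(0,1)$-form with values in $W$, and the first claim follows.

For the second, write $\overline{u_{\xi'}}\,\phi_\bz=\overline{D\xi'}-(\overline{\sigma'})_\bz$ and apply \eqref{eq:parts} with $w=\overline{\sigma'}$.
\end{proof}

The following lemma is a form of the pairing of extra eigenfunctions known from \cite{EK,Ej,Ko}.

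\begin{lemma}\label{lem:split}
The map $\xi\mapsto u_\xi$ embeds $H$ in $N$, and $N/V=H/V\oplus\overline{H/V}$. In particular $\dim H/V=\nu(\phi)$.
\end{lemma}
\begin{proof}
By \eqref{eq:Lu}, $u_\xi\in N$ for $\xi\in H$. Conversely, let $u\in N$. The form $u_z\phi\,dz+u\phi_\bz\,d\bz$ is closed, and a primitive $\xi$ of it represents an element of $H$. The map $\xi'=u\phi-\xi$ has $d\xi'=u\phi_z\,dz+u_\bz\phi\,d\bz$, so its conjugate represents an element of $H$ as well. Thus $u=\la\xi,\phi\ra+\la\xi',\phi\ra$ lies in $H+\overline H$.

Now suppose $u=u_\xi=\overline{u_{\xi'}}$ with $\xi,\xi'\in H$. The map $c=\xi+\overline{\xi'}-u\phi$ is congruent to $\xi$ modulo $W$, and to $\overline{\xi'}$ modulo $\bW$. Hence $c_\bz\in W\cap\bW^\perp=0$ and $c_z\in W^\perp\cap\bW=0$. So $c$ is constant and $u\in V$. Taking $\xi'=0$ and using fullness, we see that $u_\xi=0$ implies $\xi=0$.
\end{proof}

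%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deformations of horizontal bundles}\label{sec:full}

We fix a full harmonic map $\phi\colon\Sph^2\to\Sph^{2n}$ with horizontal bundle $W_0$. Let $\cK_0$ be its space of Jacobi fields as a map to $\Sph^{2n}$.

\subsection{The conservation law}
We need the following identity for maps that are harmonic only to finite order.

\begin{lemma}\label{lem:noether}
Let $\psi$ be a smooth map from $\Sph^2$ to $\C^l\otimes\C[\eps]/(\eps^j)$ with $\la\psi,\psi\ra=1$ and $\psi_{z\bz}=-\varrho_\eps\psi$. Then there is a map $\cJ$ with values in skew matrices, unique up to a constant, such that
\[ \cJ_z=\psi\wedge\psi_z,\qquad \cJ_\bz=-\psi\wedge\psi_\bz . \]
The map $y=\cJ\psi$ satisfies $y_{z\bz}=-\varrho_\eps y$ and $\la y,\psi\ra=0$.
\end{lemma}
\begin{proof}
The prescribed $1$-form is closed, since $\psi\wedge\psi_{z\bz}=0$. Differentiating $\la\psi,\psi\ra=1$ gives $\varrho_\eps=\la\psi_z,\psi_\bz\ra$. Hence $y_z=\psi_z+\cJ\psi_z$ and $\cJ_\bz\psi_z=\varrho_\eps\psi$, so that $y_{z\bz}=-\varrho_\eps y$. The last identity holds because $\cJ$ is skew.
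\end{proof}

\begin{prop}\label{prop:M}
The horizontal bundles near $W_0$ form a complex manifold $\cM$ of dimension $2d+n^2$. The differential of $W\mapsto\phi_W$ at $W_0$ is a real isomorphism onto $\cK_0$.
\end{prop}
\begin{proof}
Write $W=W_0$. The variety of isotropic $n$-planes in $V$ is homogeneous, so the holomorphic maps to it from $\Sph^2$ form a manifold. A tangent vector at $W$ is represented by a smooth map $Y\colon\Sph^2\to\Lambda^2V$ such that $Y_\bz$ lies in the stabiliser $W\wedge V$ of $W$.

By fullness $H^0(W)=0$. So $W$ is a sum of negative line bundles, and $H^1(\Lambda^2W^*\otimes\Omega^1)=0$. Horizontality is thus the vanishing of a holomorphic section of a vector bundle with fibre $H^0(\Lambda^2W^*\otimes\Omega^1)$. The derivative of this section sends $Y$ to the form $(w,w')\mapsto\la Y_zw,w'\ra\,dz$. We claim that it is onto.

Give $\Lambda^2V$ the symmetric pairing $(\Xi,a\wedge b)=\la\Xi a,b\ra$. By Serre duality, a functional vanishing on the image is represented by a $(0,1)$-form with values in $\Lambda^2W$. Write this form as $\bar\partial\Xi$ with $\Xi\colon\Sph^2\to\Lambda^2V$. For every tangent vector $Y$,
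\[ 0=\int(Y_z,\Xi_\bz)=\int(Y_\bz,\Xi_z). \]
Since $\bar\partial Y$ is an arbitrary form with values in $W\wedge V$, the endomorphism $\Xi_z$ kills $W$. Its image then lies in $W^\perp$. Hence $\Xi c$ represents an element of $H$ for every constant $c\in V$, and the components of $\Xi\phi$ lie in $N$.

By Lemma~\ref{lem:products} we may subtract a constant from $\Xi$ and assume $\Xi\phi=0$. By the injectivity in Lemma~\ref{lem:split}, each $\Xi c$ is then a section of $W$. So $\Xi$ is a section of $\Lambda^2W$, and the functional is zero. This proves that $\cM$ is a manifold, of dimension
\[ \chi(W^*)+\chi(\Lambda^2W^*)-\chi(\Lambda^2W^*\otimes\Omega^1)=2d+n^2. \]

Suppose that a tangent vector to $\cM$ gives $\dot\phi=0$. By \eqref{eq:J}, $\dot J$ is constant and $\dot J\phi=0$. Fullness gives $\dot J=0$, so the tangent vector is zero.

Finally, let $v\in\cK_0$. Apply Lemma~\ref{lem:noether} to $\psi=\phi+\eps v$ modulo $\eps^2$, with $\cJ=J+\eps X$. The map $X\phi+Jv$ has components in $N$ and is orthogonal to $\phi$. By Lemma~\ref{lem:products} we can change $X$ by a constant so that $X\phi=-Jv$. Then $Y=\frac12(\phi\wedge v+X)$ satisfies
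\[ Y_\bz=\phi_\bz\wedge v,\qquad Y_z=\phi\wedge v_z,\qquad Y\phi=\pi_{\bW}v. \]
The first two identities say that $Y$ is tangent to $\cM$. The induced variation satisfies $\la\dot\phi,w\ra=-\la\phi,Yw\ra=\la v,w\ra$ for $w\in W$. Since $\dot\phi$ and $v$ are real and orthogonal to $\phi$, they are equal.
\end{proof}

\subsection{The matrix $S$}
Put $\nu=\nu(\phi)$. Since $H^1(V/W)=0$, the spaces $\Gamma_W$ form a holomorphic vector bundle on $\cM$. Choose a local frame made of a basis of $V$, sections $\xi_1,\dots,\xi_\nu$ which complete it to a basis of $H$ at $W_0$, and further sections $\zeta_j$.

Write $\cQ_W$ for the form $\cQ$ of $\phi_W$. By Lemma~\ref{lem:Q}, the form that it induces on the span of the $\zeta_j$ is nondegenerate at $W_0$, and hence nearby. We add to the $\xi_i$ combinations of the $\zeta_j$, with real analytic coefficients, so as to make them orthogonal to all the $\zeta_j$. Set
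\[ u_i=u_{\xi_i},\qquad S_{ij}(W)=\cQ_W(u_i,u_j). \]
Then $S(W_0)=0$, and Lemma~\ref{lem:Q} gives, for $c\in\C^\nu$,
\begin{equation}\label{eq:kerS}
\textstyle\sum_ic_i\xi_i\in H_W\iff S(W)c=0 .
\end{equation}
In particular $\nu(\phi_W)=\dim\ker S(W)$. At $W_0$ the $u_i$ lie in the radical of $\cQ$, so that
\begin{equation}\label{eq:dS}
dS_{ij}(v)=-2\int\la d\phi,dv\ra\,u_iu_j\qquad\text{for }v\in\cK_0 .
\end{equation}

\begin{thm}\label{thm:petri}
The real analytic map $S\colon\cM\to\Sym_\nu(\C)$ is a submersion at $W_0$.
\end{thm}
\begin{proof}
Let $\Lambda\in\Sym_\nu(\C)$ satisfy $\re\tr(\Lambda\,dS(v))=0$ for all $v\in\cK_0$. We have to show that $\Lambda=0$. Write $\Lambda=L^TL$ with $L$ a square matrix, and put
\[ g=L\,(u_1,\dots,u_\nu)^T,\qquad q=\la g,g\ra+\la\bar g,\bar g\ra . \]
By \eqref{eq:dS} and an integration by parts, $q_z\phi_\bz+q_\bz\phi_z$ is orthogonal to $\cK_0$. The Jacobi operator is elliptic and self-adjoint. So there is a field $w_0\perp\phi$ such that
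\[ (w_0)_{z\bz}+\varrho w_0\equiv\tfrac12(q_z\phi_\bz+q_\bz\phi_z)\pmod\phi . \]
For $w=w_0-\frac12q\phi$, the vector $w_{z\bz}+\varrho w$ is a multiple of $\phi$. It follows that the map
\[ \psi=(\phi+\eps^2w,\ \eps g,\ \eps\bar g), \]
with values in $V\oplus\C^\nu\oplus\C^\nu$, satisfies the hypotheses of Lemma~\ref{lem:noether} modulo $\eps^3$, with $\varrho_\eps\equiv\varrho$ modulo $\eps^2$.

Each component $g_i$ equals $u_{\gamma_i}$ for some $\gamma_i\in H$. By \eqref{eq:xi}, the map $x_i=2\gamma_i-g_i\phi$ satisfies
\[ (x_i)_z=(g_i)_z\phi-g_i\phi_z,\qquad (x_i)_\bz=g_i\phi_\bz-(g_i)_\bz\phi,\qquad \la x_i,\phi\ra=g_i . \]
Let $e_i$ and $e_i'$ be the standard bases of the two copies of $\C^\nu$. We can then take
\[ \cJ=J+\eps\sum_i(x_i\wedge e_i-\bar x_i\wedge e_i')+\eps^2X \]
for some $X$. Hence $\cJ\psi=\eps\,(0,g,-\bar g)+\eps^2y_2$, and by Lemma~\ref{lem:noether} the components of $y_2$ lie in $N$. The coefficient of $\eps^2$ in $\la\cJ\psi,\psi\ra=0$ reads
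\[ \sum\Lambda_{ij}u_iu_j-\sum\bar\Lambda_{ij}\bar u_i\bar u_j+\la y_2,\phi\ra=0 . \]
By Lemma~\ref{lem:products} this is an identity in $\Sym^2N$. Project it to $\Sym^2(N/V)$, where the last term disappears. By Lemma~\ref{lem:split} the $u_i$ and $\bar u_i$ form a basis of $N/V$, so $\Lambda=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The normal form of the energy}\label{sec:normal}

We now regard $\phi$ as a map to $\Sph^m\subset\R^{2n+1}\oplus\R^k$. By Theorem~\ref{thm:petri} we can choose analytic coordinates $(t,S)$ on $\cM$ centred at $W_0$. The function $f$ and the cone $Z$ of Section~\ref{sec:model} then make sense on $\cM\times\Mat_{k\times\nu}(\C)$. We write $O(j)$ for terms vanishing to order $j$ at the origin.

\subsection{Integrating the cone}
The next construction is a version with parameters of the deformations into larger spheres of \cite{Ej,Ko}; compare also the inductive description of twistor curves in~\cite{Fe}. What matters for us is that it extends analytically and equivariantly off the cone. Write $\bu=(u_1,\dots,u_\nu)^T$, a vector of functions depending on $W$.

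\begin{prop}\label{prop:Psi}
There is an $\OO(k)$-equivariant analytic germ
\[ \Psi\colon\cM\times\Mat_{k\times\nu}(\C)\to C^{2,\alpha}(\Sph^2,\Sph^m) \]
with the following properties:
\begin{enumerate}
\item $\Psi(W,P)=(\phi_W,\,2\re P\bu)+O(|P|^2)$;
\item $\Psi$ sends $Z$ to harmonic maps;
\item $E\circ\Psi=E(\phi)+f+O(4)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\xi$ be the matrix with columns $\xi_1,\dots,\xi_\nu$, so that $\bu=\xi^T\phi_W$. The operator $\mathcal I=\Delta^{-1}\operatorname{div}$ sends $1$-forms to functions of mean zero, and $d\,\mathcal I\theta=\theta$ when $\theta$ is closed. Define a $\nu\times\nu$ matrix of functions by
\[ \eta=\tfrac12\,\xi^T\xi+\tfrac12\,\mathcal I\big(\xi^Td\xi-d\xi^T\xi\big). \]
Then $\eta+\eta^T=\xi^T\xi$. Consider the following real linear system for maps $x\colon\Sph^2\to\R^{2n+1}$ and $y\colon\Sph^2\to\C^\nu$:
\begin{equation}\label{eq:system}
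x=\phi_W-2\re\pi_{\bW}(\xi\bar B\bar y),\qquad y=\xi^Tx+\eta^T\bar B\bar y .
\end{equation}
For $B=0$ its solution is $(\phi_W,\bu)$. For small $B$ it has a unique solution, which is analytic in $(W,B)$. Put
\[ \Psi(W,P)=\frac{(x,\,2\re Py)}{|(x,\,2\re Py)|}. \]
This map is equivariant, because $B$ is invariant, and it satisfies (1).

To prove (2), let $P^TP=0$ and $PS=0$. The image $U$ of $P$ is isotropic, say of dimension $r$. So $\hat V=V\oplus U\oplus\overline U$ is the complexification of a Euclidean subspace of dimension $2(n+r)+1$.

By \eqref{eq:kerS} the columns of $\xi P^T$ belong to $H_W$. Their $z$-derivatives lie in $W^\perp$ and their $\bz$-derivatives lie in $W$. Hence the form $P\xi^Td\xi\,P^T$ is closed, and
\begin{equation}\label{eq:eta}
P\,d\eta\,P^T=P\,\xi^Td\xi\,P^T .
\end{equation}
For $w\in W^\perp$ and $\beta\in\overline U$ define elements of $\hat V$ by
\[ \hat w=w+P\xi^Tw,\qquad \hat\beta=\beta-\xi P^T\beta-P\eta P^T\beta . \]
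Using $P^TP=0$ and $\eta+\eta^T=\xi^T\xi$, one finds
\[ \la\hat w,\hat w'\ra=\la w,w'\ra,\qquad \la\hat w,\hat\beta\ra=0,\qquad \la\hat\beta,\hat\beta'\ra=0 . \]
Therefore $\hat W=\{\hat w+\hat\beta\mid w\in W,\ \beta\in\overline U\}$ is an isotropic subbundle of rank $n+r$, and $\hat w\in\hat W^\perp$ for all $w\in W^\perp$.

Let $w$ be a section of $W$ and let $\beta$ be constant. Since $P\,d\xi^Tw=0$, and by \eqref{eq:eta},
\[ d\hat w=\widehat{dw},\qquad d\hat\beta=-\big(d\xi\,P^T\beta\big)\widehat{\phantom{w}} . \]
The $(0,1)$-parts of these forms take values in $\hat W$, and the $(1,0)$-parts in $\hat W^\perp$. So $\hat W$ is horizontal.

Now take $\beta=\bar P\bar y$, so that $P^T\beta=\bar B\bar y$, and $w=x+\xi\bar B\bar y$. The first equation in \eqref{eq:system} says that $w\in W^\perp$. The second gives
\[ \hat w+\hat\beta=x+\bar P\bar y+Py . \]
Thus $\Psi(W,P)$ is a real unit section of $\hat W^\perp$. It is the harmonic map $\phi_{\hat W}$.

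For (3), note that $E(\phi_W)=E(\phi)$, because the $\phi_W$ form a connected manifold of critical points. The function $E\circ\Psi$ is even in $P$, so the second variation formula gives
\[ E(\Psi(W,P))=E(\phi)+\re\tr(PSP^T)+\sum_{i,j}B_{ji}\,\cQ_W(u_i,\bar u_j)+O(|P|^4). \]
Each $D\xi_i$ vanishes at $W_0$. By Lemma~\ref{lem:Q}, $\cQ_W(u_i,\bar u_j)$ vanishes there to second order, and (3) follows.
\end{proof}

\subsection{The finite-dimensional reduction}\label{sec:reduction}
We recall the Lyapunov--Schmidt procedure, as in~\cite{Si}, in a form that respects the symmetries. Let $\cX$ be the space of $C^{2,\alpha}$ pairs $x=(v,w)$, where $v\colon\Sph^2\to\R^{2n+1}$ is pointwise orthogonal to $\phi$, and the components of $w\colon\Sph^2\to\R^k$ are $L^2$-orthogonal to those of $\phi$. For $\Theta\in\R^{2n+1}\wedge\R^k\subset\mathfrak{so}(m+1)$ put
\[ \Phi(\Theta,x)=e^\Theta\,\frac{(\phi+v,\,w)}{|(\phi+v,\,w)|}. \]
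This is an $\OO(k)$-equivariant analytic chart of $C^{2,\alpha}(\Sph^2,\Sph^m)$ at $\phi$. In it the energy is a function $\cE(x)$ of $x$ alone. Let $\cG(x)$ be the $L^2$-gradient of $\cE$ on $\cX$. It vanishes exactly when $\Phi(\Theta,x)$ is harmonic, and
\begin{equation}\label{eq:Gtau}
\|\cG(x)\|_{L^2}\le C\,\|\tau(\Phi(\Theta,x))\|_{L^2}.
\end{equation}

The derivative of $\cG$ at $0$ is the Jacobi operator restricted to $\cX$. Its kernel $\cK$ consists of the pairs $(v,w)\in\cX$ such that $v\in\cK_0$ and $w$ has components in $N$. Let $\Pi$ be the $L^2$-projection onto $\cK$. The implicit function theorem gives a unique analytic germ $h\colon\cK\to\cK^\perp$ with $h(0)=0$ and $\cG(x+h(x))\in\cK$. It is equivariant and vanishes to second order. We set
\[ F(x)=\cE(x+h(x)),\qquad \cN=\{\Phi(\Theta,x+h(x))\mid \Theta\text{ and }x\in\cK\text{ small}\}. \]
Then $\nabla F(x)=\cG(x+h(x))$. So $\cN$ is a finite-dimensional analytic manifold whose tangent space at $\phi$ is the space of all Jacobi fields. The harmonic maps near $\phi$ are precisely the critical points of $E|_\cN$. We call $E|_\cN$ the \emph{finite-dimensional reduction} of the energy.

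\begin{thm}\label{thm:main}
Let $\phi\colon\Sph^2\to\Sph^m$ be a harmonic map of energy $4\pi d>0$, full in $\Sph^{2n}$. Put
\[ k=m-2n,\qquad \nu=\nu(\phi),\qquad a=4d+2n^2+k(2n+1)-\nu(\nu+1). \]
There are analytic coordinates $(t,S,P)\in\R^a\times\Sym_\nu(\C)\times\Mat_{k\times\nu}(\C)$ on $\cN$, centred at $\phi$, in which
\[ E|_\cN=E(\phi)+\re\tr(SP^TP). \]
On a Jacobi field $(v,w)$, the differentials of $S$ and $P$ are given by
\begin{equation}\label{eq:coords}
S_{ij}=-2\int\la d\phi,dv\ra\,u_iu_j,\qquad w\equiv2\re P\bu\ \text{ modulo linear functions of }\phi .
\end{equation}
\end{thm}
\begin{proof}
Let $x(W,P)$ be the $\cX$-component of $\Phi^{-1}(\Psi(W,P))$. By Proposition~\ref{prop:M}, Lemma~\ref{lem:split} and Proposition~\ref{prop:Psi}(1), its differential at the origin is an isomorphism onto $\cK$. Hence $\Pi x(W,P)$ is an equivariant local diffeomorphism onto $\cK$. We use it to regard $(t,S,P)$ as coordinates on $\cK$.

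The points $x$ and $\Pi x+h(\Pi x)$ differ by $O(2)$, and $\cG=O(2)$ on the segment joining them. Their energies therefore differ by $O(4)$, and Proposition~\ref{prop:Psi}(3) gives
\[ F=E(\phi)+f+O(4). \]
On $Z$ we have $\cG(x)=0$ by Proposition~\ref{prop:Psi}(2). There $x=\Pi x+h(\Pi x)$, and so $dF=0$.

If $k\ge2\nu$, Theorem~\ref{thm:det} now provides an equivariant change of coordinates, tangent to the identity, that turns $F$ into $E(\phi)+f$.

If $k<2\nu$, perform the same construction with $k'=2\nu$ in place of $k$. The maps $\Psi$, $\Phi$, $h$ and $F$ for $k$ are the restrictions of those for $k'$ to the fixed sets of $\OO(k'-k)$. The change of coordinates for $k'$ is equivariant, so it preserves the fixed set. Its restriction is the change of coordinates we need.

Finally, we append $\Theta$ to the coordinates $t$. Formula \eqref{eq:coords} follows from \eqref{eq:dS} and Proposition~\ref{prop:Psi}(1).
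\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integrability and rates of convergence}\label{sec:applications}

We keep the notation of Theorem~\ref{thm:main}. The following standard estimates go back to~\cite{Si}.

\begin{lemma}\label{lem:simon}
For all sufficiently small $x\in\cX$,
\[ |\nabla F(\Pi x)|\le C\|\cG(x)\|_{L^2},\qquad |\cE(x)-F(\Pi x)|\le C\|\cG(x)\|_{L^2}^2 . \]
\end{lemma}
\begin{proof}
Put $x'=\Pi x+h(\Pi x)$, so that $x-x'\in\cK^\perp$ and $\cG(x')\in\cK$. Up to a projection of finite corank, $\cG$ is a quasilinear operator of order two. Therefore
\[ \|\cG(x)-\cG(x')-d\cG(0)(x-x')\|_{L^2}\le\delta\,\|x-x'\|_{H^2}, \]
where $\delta\to0$ as $x\to0$ in $C^{2,\alpha}$. The elliptic estimate on $\cK^\perp$ gives $\|x-x'\|_{H^2}\le C\|\cG(x)\|_{L^2}$. Hence $\|\cG\|_{L^2}\le C\|\cG(x)\|_{L^2}$ along the segment from $x$ to $x'$, and both inequalities follow.
\end{proof}

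\subsection{Integrable Jacobi fields}
A Jacobi field is \emph{integrable to second order} if it is tangent to a smooth curve $\psi_\eps$ of maps with $\psi_0=\phi$ and $\tau(\psi_\eps)=O(\eps^3)$.

\begin{cor}\label{cor:integrable}
For a Jacobi field $(v,w)$ along $\phi$ the following are equivalent:
\begin{enumerate}
\item it is integrable;
\item it is integrable to second order;
\item the matrices \eqref{eq:coords} satisfy $PS=0$ and $P^TP=0$.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (1) implies (2). Assume (2). By \eqref{eq:Gtau} and Lemma~\ref{lem:simon}, we have $\nabla f=O(\eps^3)$ along a curve whose initial velocity has components $S$ and $P$. Since $\nabla f$ is homogeneous of degree two, (3) follows. If (3) holds, the corresponding straight line in the coordinates of Theorem~\ref{thm:main} consists of harmonic maps.
\end{proof}

\begin{example}[The spheres $\Sph^3$ and $\Sph^4$]
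Let $n=1$. For $m=3$, the equation $P^TP=0$ forces $P=0$. The harmonic maps then form a manifold, but no extra eigenfunction is integrable, in agreement with~\cite{LW}.

For $m=4$, put $e_\pm=(1,\pm i)^T$. The cone is the union of the two sets
\[ \{P=e_\pm p^T\mid p\in\C^\nu,\ Sp=0\}. \]
When $\nu=1$, this is the union of the three coordinate axes in $\C^3$.
\end{example}

\begin{example}[All the cones occur]\label{ex:all}
We reverse the construction of Proposition~\ref{prop:Psi}, cf.~\cite{Ko}. Fix $n\ge1$ and $r\ge0$. Let $\hat W\subset\hat V$ be the horizontal bundle of a full map to $\Sph^{2(n+r)}$, for instance the one given by spherical harmonics of degree $n+r$.

The projectivised fibres of $\hat W$ sweep out a set of dimension at most $n+r$ in a quadric of dimension $2(n+r)-1$. So a general isotropic $r$-plane $U$ meets no fibre of $\hat W$, and hence no fibre of $\hat W^\perp$. The image $W$ of $\hat W\cap U^\perp$ in $V=U^\perp/U\cong(U\oplus\overline U)^\perp$ is horizontal, and $W^\perp\cong\hat W^\perp\cap U^\perp$.

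Pairing with a constant vector of $\hat V$ defines a section of $(W^\perp)^*=V/W$, and this section lies in $H_W$. The resulting map $\hat V\to H_W$ has kernel $H^0(\hat W\oplus U)=U$. In particular $H^0(W)=0$. It follows that $\phi_W$ is full: by \eqref{eq:J}, a nonzero real vector $c\perp\phi_W$ would give the constant section $c+Jc$ of $W$. Counting dimensions, $\nu(\phi_W)\ge r$.

By Theorem~\ref{thm:petri}, every smaller value of $\nu$ is attained near $W$. Since $k$ is arbitrary, every triple $(n,k,\nu)$ with $n\ge1$ occurs.
\end{example}

\subsection{The \L ojasiewicz--Simon exponent}

\begin{thm}\label{thm:LS}
There is a constant $C$ such that
\[ |E(\psi)-E(\phi)|\le C\,\|\tau(\psi)\|_{L^2}^{3/2} \]
for all $\psi$ in a $C^{2,\alpha}$-neighbourhood of $\phi$. If $k\nu>0$, the inequality fails for every larger exponent. If $k\nu=0$, it holds with exponent $2$.
\end{thm}
\begin{proof}
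By Theorem~\ref{thm:main} and Lemma~\ref{lem:loj} we have $|F-E(\phi)|\le C|\nabla F|^{3/2}$, and $F$ is constant when $k\nu=0$. Both inequalities now follow from Lemma~\ref{lem:simon} and \eqref{eq:Gtau}.

If $k\nu>0$, take a straight line $\psi_\eps$ in the coordinates of $\cN$ on which $f$ is not identically zero. Then $E(\psi_\eps)-E(\phi)$ is a nonzero multiple of $\eps^3$. On the other hand $\tau(\psi_\eps)=O(\eps^2)$, because the line is tangent to a Jacobi field.
\end{proof}

Simon's method~\cite{Si} turns this exponent into explicit rates.

\begin{cor}\label{cor:rates}
Let $\phi\colon\Sph^2\to\Sph^m$ be a nonconstant harmonic map.
\begin{enumerate}
\item If a solution $\psi(t)$ of the harmonic map heat flow converges smoothly to $\phi$ as $t\to\infty$, then $\|\psi(t)-\phi\|_{L^2}=O(1/t)$.
\item Let $u$ be a smooth harmonic map from the punctured unit ball of $\R^3$ to $\Sph^m$. Suppose that $u(rx)\to\phi(x/|x|)$ smoothly on compact subsets of $\R^3\setminus\{0\}$ as $r\to0$. Then $\|u(r\,\cdot)-\phi\|_{L^2(\Sph^2)}=O(1/|\log r|)$.
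\end{enumerate}
\end{cor}
\begin{proof}
In case (2) put $\psi(t)=u(e^{-t}\,\cdot)|_{\Sph^2}$. In both cases let $e(t)=\int_t^\infty\|\dot\psi\|^2$, with norms taken in $L^2(\Sph^2)$. We claim that for large $t$
\begin{equation}\label{eq:discrete}
e(t+1)^{4/3}\le C\big(e(t-1)-e(t+1)\big).
\end{equation}

In case (1) we have $e=E(\psi)-E(\phi)$ and $\dot e=-\|\tau(\psi)\|^2$. Theorem~\ref{thm:LS} gives $e^{4/3}\le-C\dot e$, which implies \eqref{eq:discrete}.

In case (2) the harmonic map equation reads $\nabla_t\dot\psi-\dot\psi+\tau(\psi)=0$. Pairing it with $\dot\psi$ and integrating, we obtain
\[ e=E(\psi)-E(\phi)-\tfrac12\|\dot\psi\|^2\le C\|\tau(\psi)\|^{3/2}. \]
Moreover $\dot\psi$ solves a linear elliptic system whose coefficients are uniformly bounded, together with their derivatives. Interior estimates give
\[ \|\tau(\psi(t))\|^2=\|\dot\psi-\nabla_t\dot\psi\|^2\le C\big(e(t-1)-e(t+1)\big), \]
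and \eqref{eq:discrete} follows again.

We may assume $e>0$. Distinguishing whether or not $e(t+1)\le e(t-1)/2$, we see from \eqref{eq:discrete} that $e(t+1)^{-1/3}-e(t-1)^{-1/3}$ is bounded below by a positive constant. Hence $e(t)=O(t^{-3})$, and
\[ \int_t^{2t}\|\dot\psi\|\le t^{1/2}e(t)^{1/2}=O(1/t). \]
Summing over dyadic intervals gives $\|\psi(t)-\phi\|=O(1/t)$.
\end{proof}

\end{document}
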